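\documentclass[10pt,reqno]{amsproc}

\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{definition}{Definition}

\title[The Hierarchical Sigma Model and the Ricci Flow]{Renormalized Integrals for the Hierarchical Sigma Model and the Ricci Flow}
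\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integrals over maps from the two-dimensional diamond lattice, with large odd branching number, to an arbitrary closed Riemannian manifold. Integrating out one scale is an exact nonlinear transformation of integral kernels on the manifold. We prove that at weak coupling its iterates converge to the Ricci flow, on every compact time interval on which that flow is smooth. The result is non-perturbative and requires no symmetry.

We deduce a functional integral formula for the heat kernel along the Ricci flow. We also construct an asymptotically free continuum limit for every closed Einstein manifold of positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

A functional integral over a space of maps is meant to be a limit of integrals over finitely many variables. With quantum field theory in mind, B\"ar \cite{B} formalized such limits as \emph{renormalized integrals}. He showed that the heat kernel of a compact manifold $M$ is a renormalized integral over geodesic polygons. Much is now known for maps from a one-dimensional domain, see \cite{AD,BP,FS,Fu,HL}. There the limit leaves the metric of $M$ unchanged and creates at most a scalar curvature potential.

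For a two-dimensional domain the prediction is different. According to Friedan \cite{F}, the metric itself changes when short distances are integrated out, and at weak coupling it follows the Ricci flow. This picture was among Perelman's motivations \cite{P}. It has been made rigorous in perturbation theory \cite{N,CDDR}. At coupling $t$, however, a finite change of the metric builds up only over about $1/t$ scales, and formal power series do not control the actual integral over such a range.

We prove the prediction for the actual integrals when the domain is the two-dimensional diamond lattice with large odd branching number $b$. The target is any closed Riemannian manifold $(M,g)$. The model is described in Section~\ref{sec:model}. Integrating out one scale acts on integral kernels on $M$ by an explicit map $\RG$, and a kernel $k$ carries an effective metric $g_k$. Starting from a cut-off Gaussian $k_0\approx e^{-d(x,y)^2/4t}$, Theorem~\ref{thm:ricci} states that
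\[
2t\,g_{\RG^jk_0}=g\big(\tfrac{b-1}{6}\,jt\big)+O(t),
\qquad\text{where}\quad \partial_\tau g(\tau)=-2\Ric(g(\tau)),\quad g(0)=g,
\]
uniformly up to any time before the first singularity. Theorem~\ref{thm:heat} is the two-dimensional counterpart of B\"ar's formula: the distribution of the values of the field converges to the heat kernel along the Ricci flow. In Theorem~\ref{thm:cont} we remove the lattice cutoff at fixed nonzero coupling for every Einstein manifold of positive scalar curvature, whether or not it is stable under the flow.

In Section~\ref{sec:approx} we construct approximate trajectories of $\RG$ to any order. The central step is Proposition~\ref{prop:stab} in Section~\ref{sec:stab}, which shows that errors grow only polynomially in $1/t$ over $1/t$ steps. Combining high order consistency with linear stability is an idea of Strang \cite{St}. Diffeomorphisms are handled by a discrete version of DeTurck's trick \cite{D}.

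The map $\RG$ is a Migdal--Kadanoff recursion \cite{K}, and such recursions are exact on diamond lattices \cite{BO}. The non-perturbative results known to us concern highly symmetric targets, where the metric reduces to one coupling constant. The closest are those of Gaw\k{e}dzki and Kupiainen \cite{GK} for spheres in another hierarchical model, and of M\"uller and Schiemann \cite{MS} for a recursion of the present type on $\mathrm{SU}(2)$. For a general target the flow is a weakly parabolic system, and perturbations of all wavelengths on $M$ have to be controlled. Gigli and Mantegazza \cite{GM} used heat kernels to construct a deformation tangent to the Ricci flow; this is analogous to a single step of our iteration. Our proofs use the hierarchical structure, and we make no claim about the square lattice.

\section{Renormalized integrals over maps}\label{sec:model}

Given measure spaces indexed by a directed set and an integrable function on each, the limit of the integrals, if it exists, is called the renormalized integral and is denoted by $\fint$, see \cite{B}. Our measure spaces consist of maps from graphs to a closed manifold $M$ of dimension $m$.

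Fix an integer $b\ge2$ and put
\[
\beta=\frac{b-1}{6}.
\]
Let $\Gamma_0$ be one edge; its ends are the \emph{terminals}. The graph $\Gamma_{n+1}$ joins two terminals by $b$ parallel chains, each made of $b$ copies of $\Gamma_n$. Equivalently, it arises from $\Gamma_n$ by replacing every edge by $\Gamma_1$. Thus the vertex sets $V_n$ increase. The graph $\Gamma_n$ is two-dimensional in the sense that it has $b^{2n}$ edges while its terminals have distance $b^n$.

\begin{definition}
A symmetric $C^2$-function $k$ on $M\times M$ is \emph{admissible} if $k(x,x)=1$ and the tensor $g_k(X,Y)=X_xY_yk(x,y)|_{x=y}$ is positive definite. For admissible $k\ge0$ let $\vol_k$ be the volume measure of $g_k$. Put
\begin{gather*}
Z_k(x)=\int_Mk(x,y)\,\vol_k(dy),\qquad \mu_k=Z_k^{-1}\vol_k,\\
k^{[b]}(x,y)=\int_{M^{b-1}}\prod_{l=1}^bk(z_{l-1},z_l)\prod_{l=1}^{b-1}\mu_k(dz_l),\qquad z_0=x,\ z_b=y,\\
\RG k(x,y)=\left(\frac{k^{[b]}(x,y)}{\sqrt{k^{[b]}(x,x)\,k^{[b]}(y,y)}}\right)^{b}.
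\end{gather*}
Normalizing the integrand of $k^{[b]}(x,y)$ gives the law of the \emph{$k$-chain} $(z_0,\dots,z_b)$ from $x$ to $y$.
\end{definition}

The map $\RG$ commutes with diffeomorphisms of $M$. The function $Z_k$ is a local form of B\"ar's renormalization constant; a normalization of this kind appears in \cite{SWW}.

Let $k_0\geq0$ and suppose that $k_j=\RG^jk_0$ is admissible for $j<n$. Define $K_0=k_0$ and
\[
\rho_j(dz)=\frac{\mu_{k_j}(dz)}{K_j(z,z)},\qquad
K_{j+1}(x,y)=\Big(\int\prod_{l=1}^bK_j(z_{l-1},z_l)\prod_{l=1}^{b-1}\rho_j(dz_l)\Big)^b .
\]
By induction, $k_j(x,y)=K_j(x,y)/\sqrt{K_j(x,x)K_j(y,y)}$. A vertex $v$ has \emph{level} $j(v)=j$ if it is an inner junction of a chain of copies of $\Gamma_j$. On the maps $u:V_n\to M$ which send both terminals to $x$ we obtain the probability measure
\begin{equation}\label{eq:gibbs}
\PP_n^x[k_0](du)=\frac1{K_n(x,x)}\prod_{\text{edges }e}k_0\big(u(e_-),u(e_+)\big)\prod_{\text{inner }v}\rho_{j(v)}(du(v)).
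\end{equation}
The weights $\rho_j$ are the counterterms of the model. Each involves a single vertex, and they are computed from $k_0$ alone. Integrating out one level after another gives two properties.
\begin{itemize}
\item[(M1)] The marginal of $\PP_n^x[k_0]$ on $V_{n-j}$ is $\PP^x_{n-j}[k_j]$.
\item[(M2)] Given the values on $V_{n-j-1}$, the chains replacing the edges of $\Gamma_{n-j-1}$ are independent $k_j$-chains.
\end{itemize}

\begin{ex}\label{ex:flat}
On $\R^m$ the kernel $e^{-|x-y|^2/2}$ is fixed by $\RG$. Its chain is a Brownian bridge of duration $b$, sampled at integer times. The variance of a coordinate of the interpolating polygon, averaged over $[0,b]$, is $b/6-1/6=\beta$. Indeed, the bridge is the sum of this polygon and of independent bridges of duration one.
\end{ex}

\begin{ex}\label{ex:bare}
Let $g$ be a metric on $M$ and $t>0$. Let $0\le\chi_0\le1$ be a smooth cutoff, equal to one near $0$ and supported below the injectivity radius. The \emph{bare kernel at coupling $t$} is
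\[
k_0=\chi_0(d_g)\,e^{-d_g^2/4t},\qquad g_{k_0}=g/2t .
\]
If each edge is mapped to a shortest geodesic, the first product in \eqref{eq:gibbs} is $\Xi(u)\,e^{-\mathrm E(u)/2t}$. Here $\mathrm E$ is the total energy and $\Xi$ is the product of the cutoffs. This has the same form as the Gaussian factor in B\"ar's path integral.
\end{ex}

\section{Approximate trajectories}\label{sec:approx}

\subsection{Two situations}
We treat the following situations simultaneously.
\begin{itemize}
\item[(F)] $g(\tau)$, $0\le\tau\le T$, is a smooth Ricci flow. We put $t_j=t$ and $G(j)=g(j\beta t)/2t$ for $0\le j\le T/\beta t$.
\item[(E)] $\Ric(g)=\lambda g$ with $\lambda>0$. We put $t_j=1/(2\beta\lambda|j|)$ and $G(j)=g/2t_j$ for $j\le j_0<0$.
\end{itemize}
In both cases $\partial_jG=-\beta\Ric(G)$, and $2t_jG(j)$ stays in a compact set of smooth metrics. \emph{Small coupling} means that $t$ is small in (F) and that $|j_0|$ is large in (E). At most $C/t_i$ indices follow $i$, and
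\begin{equation}\label{eq:sums}
\sum_{i\le j}t_i^{\,n}\le C_nt_j^{\,n-1}\quad(n\ge2),\qquad \prod_{l\ge i}(1+Ct_l)\le C't_i^{-C'} .
\end{equation}
Constants may depend on $b$ and on the geometry unless we say otherwise. Within one step we write $t$ for $t_j$.

Lengths, derivatives and volumes are measured in the current large metric $G$, whose curvature is $O(t)$. We write $w=\exp_x^{-1}y$. The symbol $\poly$ stands for a polynomial bound in the lengths of the vectors involved. For functions on $M\times M$ we use the norm
\begin{equation}\label{eq:norm}
\|q\|=\sup_{x,y}\,e^{d_G(x,y)}\big(|q|+|\nabla q|+|\nabla^2q|\big)(x,y).
\end{equation}
Let $N_\sigma$ be the centered Gaussian law on $\R^m$ with covariance $\sigma\,\mathrm{Id}$. For a function $p$ on $\R^m$ put
\[
\tilde p=p*N_{1-1/b},\qquad h(p)=\int\partial^2p\,dN_s,\qquad s=\frac b{b+1}.
\]
The number $s$ is chosen so that $s/b^2+1-1/b=s$.

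\subsection{One step}
An \emph{amplitude} is a finite sum $a=\sum_{\alpha\ge0}t^\alpha a_\alpha$. The $a_\alpha$ are smooth symmetric functions near the diagonal which vanish on it. They are bounded in $C^\infty$ for a fixed metric; in (E) we allow powers of $\log t$ in this bound and in the estimates of this subsection. We say that $a$ has \emph{order $\nu$} if $a_\alpha$ vanishes to order $2(\nu-\alpha)$ on the diagonal for all $\alpha<\nu$.

For bounded $w$ such an amplitude is $t^\nu p(x,w)+O(t^{\nu+1/2})$. The \emph{leading polynomial} $p$ is even in $w$ and has no constant term. If $p=0$, then $a$ has order $\nu+1$, because a symmetric function has even order of vanishing along the diagonal. With a fixed symmetric cutoff $\chi\geq0$ near the diagonal, put
\[
k[G,a]=\chi\,\exp\big(-\tfrac12d_G^2+a\big).
\]
Changing $\chi$ has an effect $O(t^\infty)$. Adding an amplitude of order $\nu\geq2$ has an effect $O(t^\nu)$. Both statements hold in the norm \eqref{eq:norm}, also with more derivatives.

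\begin{lemma}\label{lem:step}
Let $a$ have order $2$. Then $\RG k[G,a]$ has an asymptotic expansion $k[G-\beta\Ric(G),a']$, where $a'$ is a formal amplitude of order $2$. Each Taylor coefficient of $a'$ along the diagonal is a polynomial in derivatives of the $a_\alpha$ and depends smoothly on a finite jet of $2tG$.

If an amplitude of order $\nu\ge2$ with leading polynomial $p$ is added to $a$, then $a'$ changes by an amplitude of order $\nu$ with leading polynomial
\[
Lp(w)=b^2\big(\tilde p(w/b)-\tilde p(0)\big).
\]
\end{lemma}

\begin{proof}
The phase $\frac12\sum_ld_G(z_{l-1},z_l)^2$ has a unique nondegenerate minimum, at equally spaced points on the geodesic from $x$ to $y$. Its value there is $d_G(x,y)^2/2b$. Laplace's method gives an expansion $\exp(-d_G^2/2+\sum_{\alpha\geq0} t^\alpha a''_\alpha)$ for $\RG k$. Distances above $t^{-1/10}$ contribute $O(t^\infty)$. Below that distance the method consists of Taylor expansion and Gaussian integration, which gives the stated dependence on the data.

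Let $a=0$. The Hessian of the phase is the index form on broken Jacobi fields vanishing at $0$ and $b$. To first order in the curvature it equals
\[
\int_0^b\big(|Y'|^2-b^{-2}\langle \mathrm{Rm}(Y,w)w,Y\rangle\big)
\]
on piecewise linear fields $Y$ in a parallel frame. By Example~\ref{ex:flat}, its determinant to the power $-1/2$ is a constant times $1+\frac{\beta}{2b}\Ric(w,w)+\dots$, where the dots vanish to third order on the diagonal. All other factors, including $Z_k$, are constant up to a smooth function multiplied by $t$. After normalization on the diagonal they contribute terms of order $2$. Taking the $b$-th power gives
\[
\log\RG k=-\tfrac12d_G^2+\tfrac\beta2\Ric(w,w)+\dots=-\tfrac12d^2_{G-\beta\Ric(G)}+\dots
\]
The last remainder is symmetric and therefore has order $2$.

To leading order, an added amplitude is averaged over the Euclidean chain. Each of the $b$ steps of that chain has mean $w/b$ and covariance $(1-1/b)\mathrm{Id}$. The change in $\mu_k$ contributes only a constant at this order. Taking the $b$-th power and normalizing gives $Lp$.
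\end{proof}

The operator $L$ is triangular with respect to the degree and has eigenvalue $b^{2-2n}$ in degree $2n$. It fixes quadratic forms and satisfies $h(Lp)=h(p)$. Hence every leading polynomial is the sum of a quadratic form and a \emph{stable} part in $\ker h$. On stable polynomials the spectral radius of $L$ is at most $b^{-2}$.

\subsection{All orders}

\begin{prop}\label{prop:approx}
For every $P$ there are kernels $\bar k_j=k[G_j,a_j]$, with $a_j$ of order $2$, such that
\begin{equation}\label{eq:res}
\RG\bar k_j-\bar k_{j+1}=O(t_j^P)
\end{equation}
in the norm \eqref{eq:norm} with three derivatives. In \textup{(F)} we also have $\bar k_0-k_0=O(t^P)$ for the bare kernel $k_0$ of $g(0)$.

In $C^\infty$ with respect to a fixed metric, $G_j-G(j)$ is $O(1)$ in \textup{(F)} and $O(\log|j|)$ in \textup{(E)}, and $G_{j+1}-G_j=-\beta\Ric(G(j))+o(1)$.
\end{prop}

\begin{proof}
We use expansions in $t_j$ whose coefficients are sequences in $j$ of the following kinds. In (F) a \emph{slow} sequence is a smooth function of $j\beta t$. A \emph{transient} sequence is independent of $t$ and decays exponentially in $j$, in $C^\infty$. In (E) the slow sequences are the polynomials in $\log t_j$, and there are no transient ones. By Taylor's formula, expansions with slow plus transient coefficients are preserved by products and by the shift $j\mapsto j+1$. The metrics $G_j$ will have only slow coefficients.

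We arrange by induction on $\nu\ge2$ that $\res_j=\log(\RG\bar k_j/\bar k_{j+1})$ has order $\nu$. In (F) we also arrange that $\log(\bar k_0/k_0)$ has order $\nu-1$ with quadratic leading polynomial. By Lemma~\ref{lem:step}, the choice $G_j=G(j)$, $a_j=0$ works for $\nu=2$.

First add to $G_j$ a tensor $H=t_j^{\nu-2}\cdot(\text{slow})$. By Lemma~\ref{lem:step}, up to order $\nu+1$ this changes $\res_j$ by $\frac12(\partial_jH+\beta\Ric'_G(H))(w,w)$. So we can remove the slow quadratic part of the leading polynomial by solving
\[
\partial_jH+\beta\Ric'_G(H)=S
\]
with $S=t_j^{\nu-1}\cdot(\text{slow})$. Recall from \cite{D} that $2\Ric_G'(H)=\Delta_LH-\mathrm{Lie}_{B(H)}G$, where $\Delta_L$ is the Lichnerowicz Laplacian and $B$ is a first order operator. Since $\Ric_G'(\mathrm{Lie}_XG)=\mathrm{Lie}_X\Ric(G)$, a solution is $H=H_1+\mathrm{Lie}_XG$, where
\[
\partial_jH_1+\tfrac\beta2\Delta_LH_1=S,\qquad \partial_jX=\tfrac\beta2B(H_1).
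\]
In (F) these are a linear parabolic equation and an integration in $\tau=j\beta t$. We take $X(0)=0$ and choose $H_1(0)$ to cancel the leading polynomial of $\log(\bar k_0/k_0)$.

In (E) we have $\partial_j=2\beta\lambda t^2\partial_t$. For $H_1=t^{\nu-2}h_1(\log t)$ the first equation prescribes
\[
\big(2\lambda\,\partial_{\log t}+2\lambda(\nu-2)+\Delta_L^g\big)h_1
\]
as a polynomial in $\log t$. On the kernel of the self-adjoint elliptic operator $2\lambda(\nu-2)+\Delta_L^g$ we integrate. On its complement we use a finite Neumann series. The equation for $X$ is solved by $t^{\nu-1}$ times a polynomial in $\log t$. For $\nu=2$ the source contains no logarithm, so $H=O(\log|j|)$.

Next add to $a_j$ an amplitude of order $\nu$ with leading polynomial $p_j$. This changes the leading polynomial of $\res_j$ by $Lp_j-p_{j+1}$. The remaining slow part is stable and is removed by applying $(1-L)^{-1}$. For the transient part we may use the operator $L$ of $g(0)$. Its quadratic component is removed by summing from $j$ to infinity. Its stable component is removed by solving the recursion forward, with any initial value. We choose that value to cancel the stable leading part of $\log(\bar k_0/k_0)$. This completes the induction, which we stop at $\nu=P+1$.
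\end{proof}

\section{Stability}\label{sec:stab}

From now on $b$ is odd and large. Let $\BB_j$ be the space of symmetric $C^2$-functions vanishing on the diagonal, with the norm \eqref{eq:norm} for $G_j$.

\subsection{The linearization}
For a vector field $X$ put $\XX_jX=(X_x+X_y)\bar k_j\in\BB_j$. This is the infinitesimal effect of a diffeomorphism.

\begin{lemma}\label{lem:lin}
For $q,q'$ in a ball of fixed radius in $\BB_j$ we have
\begin{gather*}
\RG(\bar k_j+q)=\RG\bar k_j+\LL_jq+\mathcal N_j(q),\\
\|\mathcal N_j(q)-\mathcal N_j(q')\|\le C(\|q\|+\|q'\|)\|q-q'\|,
\end{gather*}
where $\LL_j:\BB_j\to\BB_{j+1}$ is linear and uniformly bounded, and $\mathcal N_j(0)=0$. Moreover,
\begin{equation}\label{eq:gauge}
\|\LL_j\XX_jX-\XX_{j+1}X\|\le Ct_j^P\|X\|_{C^2}.
\end{equation}
\end{lemma}

\begin{proof}
The map $q\mapsto g_q$ is bounded into continuous tensors. On a small ball, $g_k$, $Z_k$ and $k^{[b]}(x,x)$ stay uniformly positive, so $\RG$ is defined even if $k$ changes sign.

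Balls of radius $r$ have volume at most $Cr^m$. Hence the convolution of $b$ kernels bounded by $e^{-d}$ is bounded by $Ce^{-3d/4}$. Derivatives in $x$ and $y$ fall only on the two outer factors. The $b$-th power restores the decay required in $\BB_{j+1}$. Thus $\RG$ is composed of uniformly bounded multilinear maps and smooth functions of positive quantities, which proves the first assertion.

Invariance under diffeomorphisms gives $\LL_j\XX_jX=(X_x+X_y)\RG\bar k_j$. Now \eqref{eq:gauge} follows from \eqref{eq:res}.
\end{proof}

Dropping the index $j$, we have near the diagonal
\begin{equation}\label{eq:L}
\begin{aligned}
\LL q(x,y)&=\RG\bar k(x,y)\big(\Lambda(x,y)-\tfrac12\Lambda(x,x)-\tfrac12\Lambda(y,y)\big),\\
\Lambda(x,y)&=b\,\EE\Big[\sum_{l=1}^b\frac q{\bar k}(z_{l-1},z_l)+\sum_{l=1}^{b-1}\omega(z_l)\Big].
\end{aligned}
\end{equation}
The expectation is over the $\bar k$-chain from $x$ to $y$, and division by $\bar k$ means that the corresponding factor of the density is omitted. The function $\omega$ is the variation of $\log\mu_k$:
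\begin{equation}\label{eq:omega}
\omega(z)=\omega_0(z)-\frac1{Z_{\bar k}(z)}\int\big(q(z,z')+\bar k(z,z')\omega_0(z')\big)\vol_{\bar k}(dz'),
\qquad\omega_0=\tfrac12\tr_{g_{\bar k}}g_q .
\end{equation}

We shall represent $q$ by a function on the tangent bundle. Let $\FF$ be the space of $C^2$-functions $\phi$ on $\R^m$ with $\phi(0)=0$, $\partial\phi(0)=0$ and
\[
|\phi|=\sup_we^{-|w|^2/8}|\partial^2\phi(w)|<\infty .
\]
We split $\phi=\frac12h(w,w)+r$ with $h=h(\phi)$. The projections onto $h$ and $r$ are bounded independently of $b$.

\subsection{The Euclidean case}
Let $\bar k=e^{-|x-y|^2/2}$ on $\R^m$ and
\[
q(x,y)=\bar k(x,y)\big(\phi(x,y-x)+\phi(y,x-y)\big),\qquad \phi(x,\cdot)\in\FF .
\]
Then $\omega_0(z)=-\tr\partial^2\phi(z,0)$. We have $\Lambda(x,y)=\Lambda_+(x,y)+\Lambda_+(y,x)$, where $\Lambda_+$ collects the terms based in the first half of the chain:
\begin{equation}\label{eq:half}
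\begin{aligned}
\Lambda_+(x,y)={}&b\,\EE\,\phi(x,z_1-x)\\
&+b\sum_{1\le l<b/2}\EE\big[\phi(z_l,z_{l+1}-z_l)+\phi(z_l,z_{l-1}-z_l)+\omega(z_l)\big].
\end{aligned}
\end{equation}
As a function of $w=y-x$, the constant term of $\Lambda_+$ is removed in \eqref{eq:L}. A linear term $\langle X(x),w\rangle$ represents $\XX X$. The function
\[
\psi_X(x,w)=-\tfrac12\langle X(x+w)-X(x),w\rangle
\]
also represents $\XX X$. Given a convolution operator $\mathsf Y$ with values in vector fields, we therefore put
\[
\mathsf T\phi=\Lambda_+-(\text{affine part of $\Lambda_+$ at $w=0$})-\psi_{\mathsf Y\phi}.
\]
It has the form $\mathsf T\phi(x)=\int\mathsf t(d\zeta)\,\phi(x+\zeta)$, where $\mathsf t$ takes values in operators on $\FF$. Let
\[
s_l=l(1-l/b),\qquad \pi=\frac2{b-3}\sum_{2\le l<b/2}N_{s_l},
\]
so that $\pi$ is a probability measure. Let $\Pi$ be the projection of $\FF$ onto the $h$-component.

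\begin{lemma}\label{lem:flat}
There is an $\mathrm O(m)$-equivariant choice of $\mathsf Y$ such that $\mathsf t=\pi\,\Pi+\mathsf e$ and
\[
\int\big(1+|\zeta|^2/b\big)\,\|\mathsf e(d\zeta)\|\le Cb^{-1/2},
\]
where $C$ depends only on $m$. The blocks $\mathsf e_{hh}$, $\mathsf e_{hr}$ and $\mathsf e_{rh}$ have integral zero.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $b$ and $l$. Only second derivatives in $w$ matter. The first term of \eqref{eq:half} has second derivative $b^{-1}\partial^2\tilde\phi(x,w/b)$ and contributes $O(1/b)$. In the term $l=1$, the vector $w$ enters only through means of size $O(w/b)$ of Gaussian densities with uniformly nondegenerate covariance. So this term also contributes $O(1/b)$.

Let $2\le l<b/2$ and $\theta=l/b$. We compute the symbol by inserting $\phi(x,v)=e^{\ii\xi x}\phi(v)$. The point $z_l-x$ has mean $\theta w$ and variance $s_l$. Its covariances with $z_{l+1}-z_l$ and $z_{l-1}-z_l$ are $-\theta$ and $-(1-\theta)$. Completing the square shows that the $l$-th term has symbol
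\[
b\,e^{\ii\theta\xi w}\,e^{-s_l|\xi|^2/2}\,U(w),
\]
where, by \eqref{eq:omega},
\begin{align*}
U(w)&=\tilde\phi(w/b-\ii\theta\xi)+\tilde\phi(-w/b-\ii(1-\theta)\xi)+\hat\omega,\\
\hat\omega&=(1-e^{-|\xi|^2/2})\,\omega_0-\int(1+e^{-\ii\xi v})\,\phi(v)\,N_1(dv).
\end{align*}
The entire function $\tilde\phi$ satisfies
\[
|\partial^n\tilde\phi(a+\ii y)|\le C_n|\phi|\,(1+|y|)^n\exp\Big(|a|^2+\frac{|y|^2}{2(1-1/b)}\Big).
\]
Moreover, $s_l-(1-\theta)^2/(1-1/b)\ge(1-\theta)(l-1)\ge l/4$.

Put $\eta=\sqrt l\,\xi$. We write $A=O_l(\eps)$ if $e^{-s_l|\xi|^2/2}A$ and each of its $\eta$-derivatives is bounded by
\[
\eps\,|\phi|\;\poly(\eta,w)\,\exp\big(-|\eta|^2/8+|w|^2/b^2\big).
\]
By Fourier inversion, the kernel of $e^{-s_l|\xi|^2/2}A$ then has total variation $O(\eps)$, also with the weight $1+|\zeta|^2/l$. In this notation a factor $\xi$ counts as $l^{-1/2}$.

The point of the normalization $Z_k$ is a cancellation in $U(0)$. The value and the $\xi$-gradient of $U(0)$ at $\xi=0$ are
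\[
2\big(\tilde\phi-\phi*N_1\big)(0)\qquad\text{and}\qquad-\ii\,\partial\big(\tilde\phi-\phi*N_1\big)(0).
\]
Both are $O(1/b)$. Similarly $\partial^2\tilde\phi(0)=h+O(1/b)$. Taylor's formula now gives
\begin{align*}
U(0)&=O_l(l^{-1}), & U(w)-U(0)&=O_l(b^{-1}l^{-1/2}),\\
\partial U(0)&=O_l(b^{-1}l^{-1/2}), & \partial U(w)-\partial U(0)&=O_l(b^{-2}),\\
&& \partial^2U(w)-2b^{-2}h&=O_l(b^{-2}l^{-1/2}).
\end{align*}
With $\odot$ denoting the symmetric product, the second $w$-derivative of the symbol is
\[
e^{\ii\theta\xi w}e^{-s_l|\xi|^2/2}\Big(b\,\partial^2U+2\ii l\,\xi\odot\partial U-\frac{l^2}b\,\xi\odot\xi\;U\Big).
\]
Each of the three summands is $O_l(1/b)$, and $\theta|\xi|\le l^{-1/2}|\eta|$. Therefore this expression equals
\begin{equation}\label{eq:symbol}
e^{-s_l|\xi|^2/2}\Big(\frac2b\,h+\ii\xi\odot Y_l+O_l(b^{-1}l^{-1/2})\Big),
\end{equation}
where
\[
Y_l=2l\,\partial U(0)+\ii\,\frac{l^2}b\,\xi\,U(0)=O_l(\sqrt l/b).
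\]

Let $\mathsf Y$ have the symbol $-\sum_le^{-s_l|\xi|^2/2}Y_l$. For $X=e^{\ii\xi x}\hat X$ the symbol of $\psi_X$ is $-\frac12(e^{\ii\xi w}-1)\langle\hat X,w\rangle$. Its second derivative is $-\ii\xi\odot\hat X+O(|\xi|^2|w||\hat X|)$. Subtracting $\psi_{\mathsf Y\phi}$ thus removes the middle term of \eqref{eq:symbol}, at the cost of another error $O_l(b^{-1}l^{-1/2})$. These errors sum to $O(b^{-1/2})$. The first terms in \eqref{eq:symbol} sum to $(1-3/b)\,\pi\,\Pi$. This proves the estimate.

Finally, at $\xi=0$ we have
\[
\partial^2(\mathsf T\phi)(w)=\frac{b+1}{2b}\,\partial^2\tilde\phi(w/b)+\frac{b-1}{2b}\,\partial^2\tilde\phi(-w/b).
\]
This map fixes quadratic forms and preserves $h(\phi)$. The last assertion follows.
\end{proof}

We note the form of $\mathsf Y$ for later use. For $l\ge2$ the joint laws occurring above are nondegenerate. Hence $\mathsf Y$ integrates $\phi(x+\zeta,v)$ and $\omega_0(x+\zeta)$ against sums of Gaussian densities multiplied by polynomials.

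\subsection{The curved case}
Let $\phi$ be a function on $TM$ which lies in $\FF$ on each fiber. Put $\varrho=t_j^{-1/10}$, and let $\chi_j(w)$ be a radial cutoff from $|w|=\varrho$ to $|w|=2\varrho$. Define
\[
q_\phi(x,y)=q^+(x,y)+q^+(y,x),\qquad q^+(x,y)=\chi_j(w)\,e^{-|w|^2/2}\phi(x,w).
\]
We use two norms. The first is $\|\phi\|_2^2=\int_M(|h|^2+|r|^2)\,d\vol_{G_j}$. The second, $\|\phi\|_\CC$, is the supremum of the $\FF$-norms of $\phi$ and of its first two horizontal derivatives. They satisfy
\begin{equation}\label{eq:norms}
\|q_\phi\|\le C\|\phi\|_\CC,\qquad\|\phi\|_2\le Ct^{-m/4}\|\phi\|_\CC .
\end{equation}

\begin{lemma}\label{lem:curved}
There is $b_0=b_0(m)$ such that the following holds for odd $b\ge b_0$ and small coupling. There are linear maps $\TT_j$ and $\mathcal Y_j$ with
\begin{gather}
\LL_jq_\phi=q_{\TT_j\phi}+\XX_{j+1}\mathcal Y_j\phi+O(t^\infty)\|\phi\|_\CC,\qquad\|\mathcal Y_j\phi\|_{C^2}\le C\|\phi\|_\CC,\label{eq:lift}\\
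\|\TT_j\phi\|_\CC\le\tfrac12\|\phi\|_\CC+C\|\phi\|_2,\label{eq:smooth}\\
\|\TT_j\phi\|_2\le(1+Ct_j)\|\phi\|_2.\label{eq:energy}
\end{gather}
The constant in \eqref{eq:energy} does not depend on $P$. Moreover, for every $q\in\BB_j$ there are $\psi$ and $X$, linear in $q$, with
\begin{equation}\label{eq:enter}
\LL_jq=q_\psi+\XX_{j+1}X+O(t^\infty)\|q\|,\qquad\|\psi\|_\CC+\|X\|_{C^2}\le C\|q\|.
\end{equation}
\end{lemma}

\begin{proof}
We regard $\phi$ as an equivariant $\FF$-valued function on the orthonormal frame bundle of $G_j$. For $\zeta\in\R^m$ let $T_\zeta$ be composition with the time-one flow of the standard horizontal vector field given by $\zeta$. This flow preserves the natural measure. So $T_\zeta$ is an isometry of $L^2$, with inverse $T_{-\zeta}$. Any equivariant Euclidean convolution operator can be transplanted to $M$ by replacing the translation $\phi(x+\zeta)$ by $T_\zeta\phi$.

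\emph{Step 1: construction.}
Every term of $\LL_jq$ contains the factor $(\bar k_j^{[b]})^{b-1}$, which has Gaussian decay together with its derivatives. Hence the region $|w|\ge\varrho$ contributes $O(t^\infty)$ in $\BB_{j+1}$.

For $q=q_\phi$ define $\Lambda_+$ as in \eqref{eq:half}, using the terms of \eqref{eq:L} based at $z_l$ with $l<b/2$. Define the vector field $X_1$ by $g_{\bar k_{j+1}}(X_1,\cdot)=d_y\Lambda_+|_{y=x}$. Let $X_2$ be the result of applying to $\phi$ the transplant of $\mathsf Y$, with its kernel cut off smoothly at $|\zeta|\approx\varrho$. The function
\[
\RG\bar k_j(x,y)\big(\Lambda_+(x,y)-\Lambda_+(x,x)\big)-(X_1)_x\bar k_{j+1}(x,y)-\tfrac12\XX_{j+1}X_2(x,y)
\]
vanishes to second order at $y=x$. Adding its transpose gives $\LL_jq_\phi-\XX_{j+1}(X_1+X_2)$. We express it in the normal coordinates of $G_{j+1}$ and multiply by $\chi_{j+1}(w)e^{|w|^2/2}$. This defines $\TT_j\phi$. With $\mathcal Y_j\phi=X_1+X_2$ we obtain the identity in \eqref{eq:lift}.

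For general $q$, let $\Lambda_+$ contain the edges and vertices of the first half of the chain and one half of the middle edge. Then $y$ enters only through $\bar k_j$. So $\bar k_j^{[b]}\Lambda_+$ is bounded by $C\|q\|$, together with two derivatives in $x$ and any fixed number in $y$. For $|w|\le2\varrho$ we have $\bar k_j^{[b]}\ge ce^{-|w|^2/2b}$. The resulting growth of $\Lambda_+$ is absorbed by the weight of $\FF$. The same construction with $X_2=0$ proves \eqref{eq:enter}. The same argument bounds $X_1$ in \eqref{eq:lift}, and $X_2$ is given by a smooth kernel.

\emph{Step 2: comparison with $\R^m$.}
Fix a frame at $x$ and let $|w|\le2\varrho$. Integration points farther from $x$ than a large multiple of $\varrho$ contribute $O(t^\infty)$, and so do the cutoffs. On the remaining region use normal coordinates at $x$. Squared distances, volume densities, parallel transport, $\log\bar k_j$ and $Z_{\bar k_j}$ agree with their Euclidean counterparts up to $O(t\,\poly)$, also after differentiation. These errors are uniformly small. The same holds for $\log\RG\bar k_j$ and for the passage from $G_j$ to $G_{j+1}$. No term of size $\sqrt t$ occurs, because the first derivatives of the metric vanish at $x$.

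In each term $\phi$ occurs once, either as $\phi(z,v)$ or through $\tr\partial^2\phi(z,0)$. Take $\zeta=\exp_x^{-1}z$ and the parallel translate of $v$ to $x$ as integration variables. Then $\phi(z,v)$ is exactly $(T_\zeta\phi)(v)$. Two terms are special: in the first term of \eqref{eq:half} we have $\zeta=0$, and for the edge from $z_1$ back to $x$ we have exactly $v=-\zeta$.

In no term does the argument of $\phi$ depend on $w$. All $w$-derivatives therefore fall on the densities. These are Gaussian up to factors $1+O(t\,\poly)$, or, in the case of $X_2$, Gaussians times polynomials with errors of the same kind. Integration against the weight $e^{|v|^2/8}$ produces growth at most $\poly\cdot e^{C|w|^2/b^2}$, with $C$ independent of $b$. So the weight of $\FF$ absorbs all polynomial factors, and also its own change from $G_j$ to $G_{j+1}$. Up to $O(t^\infty)$, the difference between $\TT_j\phi$ and the transplant of $\mathsf T$ is thus bounded in $\FF$ by
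\[
Ct\Big(|\phi|+\int e^{-c|\zeta|^2}|T_\zeta\phi|\,d\zeta\Big).
\]
Consequently
\begin{equation}\label{eq:compare}
\TT_j=\int\mathsf t(d\zeta)\,T_\zeta+O(t)\qquad\text{in the operator norm for }\|\cdot\|_2 .
\end{equation}
The corrections of Proposition~\ref{prop:approx} affect the errors above only by $o(t)\,\poly$. So for small coupling the constant in \eqref{eq:compare} is independent of $P$.

The term with $\zeta=0$ acts on each fiber separately. Its norm for $\|\cdot\|_\CC$ is at most $C(m)/b+O(t)\le\frac12$. In all other terms, two derivatives in $x$ fall on smooth densities, or on the fiber variable of $\phi(z_1,\exp_{z_1}^{-1}x)$. They are controlled by $\|\phi\|_2$ through the Cauchy--Schwarz inequality. This proves \eqref{eq:smooth}.

\emph{Step 3: the energy estimate.}
Let $\Delta=\nabla^*\nabla$ act on symmetric $2$-tensors, for the metric $G_j$. We use the short time asymptotics of the heat kernel \cite[Thm.~2.30]{BGV}. For fixed $\sigma>0$ it says that the kernel of $e^{-\sigma\Delta/2}$ is the density of $N_\sigma$ times parallel transport, up to a factor $1+O(t\,\poly)$ and an error $O(t^\infty)$. By Schur's test,
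\[
\int\pi(d\zeta)\,T_\zeta=A+O(t),\qquad A=\frac2{b-3}\sum_{2\le l<b/2}e^{-s_l\Delta/2}.
\]
In the rest of this step $\|\cdot\|$ is the $L^2$-norm, and $c$, $C$ depend only on $m$. Put $D(h)=\|\min(1,b\Delta)^{1/2}h\|$. A fixed proportion of the $s_l$ exceed $b/8$. Hence
\[
\|Ah\|^2\le\|h\|^2-cD(h)^2,\qquad D(Ah)\le D(h).
\]
We also have $\|(T_\zeta-1)h\|\le\min(2\|h\|,|\zeta|\,\|\nabla h\|)$. Splitting $h$ at the eigenvalue $1/b$ gives
\begin{equation}\label{eq:shift}
\|(T_\zeta-1)h\|\le C(1+|\zeta|/\sqrt b)\,D(h).
\end{equation}

Let $E$ be the transplant of $\mathsf e$, and let $\eps=Cb^{-1/2}$. In the three blocks with integral zero we may replace $T_\zeta$ by $T_\zeta-1$. Lemma~\ref{lem:flat} and \eqref{eq:shift} yield
\begin{gather*}
\|E_{hh}h\|+\|E_{rh}h\|\le\eps D(h),\qquad\|E_{hr}r\|+\|E_{rr}r\|\le\eps\|r\|,\\
|\langle h_1,E_{hr}r\rangle|\le\eps D(h_1)\|r\|.
\end{gather*}
Equivariance under $-\mathrm{Id}$ shows that $\mathsf e_{hh}$ is even in $\zeta$. In this block we may therefore replace $T_\zeta$ by
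\[
\tfrac12(T_\zeta+T_{-\zeta})-1=-\tfrac12(T_\zeta-1)^*(T_\zeta-1),
\]
which gives $|\langle h_1,E_{hh}h\rangle|\le\eps D(h_1)D(h)$. Taking $h_1=Ah$ we find
\begin{align*}
\|Ah+E_{hh}h+E_{hr}r\|^2&+\|E_{rh}h+E_{rr}r\|^2\\
&\le\|h\|^2-cD(h)^2+C\eps\big(D(h)^2+\|r\|^2\big).
\end{align*}
For $b\ge b_0(m)$ this is at most $\|h\|^2+\|r\|^2$. Together with \eqref{eq:compare} this proves \eqref{eq:energy}.
\end{proof}

\subsection{Exact trajectories}

\begin{prop}\label{prop:stab}
Let $b\ge b_0$ be odd. There is $C_0$, independent of $P$, such that the following holds for $P\ge2C_0+4$ and small coupling.
\begin{itemize}
\item[(a)] $\|\LL_{j-1}\cdots\LL_i\|\le t_i^{-C_0}$ for all $i\le j$.
\item[(b)] If $k_i\ge0$ and $k_i-\bar k_i=O(t_i^P)$ in $\BB_i$, then $k_j=\RG^{j-i}k_i$ is admissible for all $j\ge i$ in the index range, and
\[
\|k_j-\bar k_j\|\le t_j^{P-C_0-2}.
\]
\item[(c)] Two trajectories as in \textup{(b)} which start at or before $i$ satisfy $\|k_j-k_j'\|\le4t_i^2$ for $j\ge i$.
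\end{itemize}
\end{prop}

\begin{proof}
(a) We construct a decomposition
\[
\LL_{j-1}\cdots\LL_iq=q_{\phi_j}+\XX_jX_j+\delta_j,
\]
starting from $\delta_i=q$, $\phi_i=0$, $X_i=0$. Apply \eqref{eq:lift} to the first summand, \eqref{eq:gauge} to the second and \eqref{eq:enter} to the third. This gives
\begin{gather*}
\phi_{j+1}=\TT_j\phi_j+\psi(\delta_j),\qquad X_{j+1}=X_j+\mathcal Y_j\phi_j+X(\delta_j),\\
\|\delta_{j+1}\|\le Ct_j^PS_j,\qquad\text{where}\quad S_j=\|\phi_j\|_\CC+\|X_j\|_{C^2}+\|\delta_j\|.
\end{gather*}

Consider the contribution of one source $\delta_l$ to the later $\phi_j$ and $X_j$. By \eqref{eq:norms}, \eqref{eq:energy} and \eqref{eq:sums}, its $\|\cdot\|_2$-norm is at most a fixed power of $1/t_l$ times $\|\delta_l\|$. By \eqref{eq:smooth}, the same holds for its $\CC$-norm. The vector field receives at most $C/t_l$ increments, and the $C^2$-norms for $G_l$ and $G_j$ agree up to a fixed power of $t_l$. So there is $C_1$, independent of $P$, such that
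\[
S_j\le t_i^{-C_1}\|q\|+C\sum_{i\le l<j}t_l^{P-C_1}S_l .
\]
For $P\ge C_1+2$ and small coupling, \eqref{eq:sums} gives $S_j\le2t_i^{-C_1}\|q\|$. We take $C_0=C_1+1$.

(b) The difference $q_j=k_j-\bar k_j$ satisfies $q_{j+1}=\LL_jq_j+O(\|q_j\|^2+t_j^P)$. Suppose the bound holds before $j$. Then $\|q_l\|^2\le t_l^P$ for $l<j$. By (a) and \eqref{eq:sums},
\[
\|q_j\|\le C\sum_{l\le j}t_l^{P-C_0}\le Ct_j^{P-C_0-1}\le t_j^{P-C_0-2}.
\]
This closes the induction and also shows that $g_{k_j}$ is positive definite.

(c) By (b) and Lemma~\ref{lem:lin}, the difference $D_j=k_j-k_j'$ satisfies
\[
D_{j+1}=\LL_jD_j+O(t_j^{P-C_0-2})\|D_j\|.
\]
Since $\sum_lt_l^{P-2C_0-2}$ is small, (a) gives $\|D_j\|\le2t_i^{-C_0}\|D_i\|\le4t_i^{P-2C_0-2}$.
\end{proof}

\section{The Ricci flow}

Throughout this section $b\ge b_0(m)$ is odd.

\subsection{Renormalization of the metric}

\begin{thm}\label{thm:ricci}
Let $(M,g)$ be a closed Riemannian manifold whose Ricci flow $g(\tau)$, with $g(0)=g$, is smooth on $[0,T]$. Let $k_0$ be the bare kernel at coupling $t$.

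For all sufficiently small $t$ the kernels $k_j=\RG^jk_0$ are admissible for $0\le j\le T/\beta t$. Uniformly in these $j$ and on $M$, respectively $M\times M$,
\[
2t\,g_{k_j}=g(j\beta t)+O(t),\qquad k_j=\exp\Big(-\frac{d_{g(j\beta t)}^2}{4t}\Big)+O(t).
\]
Moreover, perturbation theory is asymptotic to all orders: for every $Q$, the kernels of Proposition~\ref{prop:approx} with $P$ large satisfy $\|k_j-\bar k_j\|\le t^Q$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:stab}(b) in situation (F) with $i=0$. This gives admissibility and the last assertion. The norm \eqref{eq:norm} controls $k_j-\bar k_j$ and also $g_{k_j}-g_{\bar k_j}$. The two formulas hold for $\bar k_j$, because $2tG_j=g(j\beta t)+O(t)$ and $a_j$ has order $2$.
\end{proof}

\subsection{Functional integral formula for the heat kernel}
Let $K(x,\tau;y,0)$ be the fundamental solution of $\partial_\tau+\Delta_{g(\tau)}$ on functions, where $\Delta=\delta d$. As a function of its second pair of arguments it is the conjugate heat kernel of the Ricci flow. Put $n=n(t)=\lfloor T/\beta t\rfloor$. The spaces of maps $V_n\to M$ with the measures $\PP_n^x[k_0]$ form a family of measure spaces, directed by $t\searrow0$. For $f\in C(M)$ let
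\[
\bar f(u)=b^{-2n}\sum_{\text{edges }e}f(u(e_-)).
\]

\begin{thm}\label{thm:heat}
Under the assumptions of Theorem~\ref{thm:ricci},
\[
\fint\bar f(u)\;\PP^x_n[k_0](du)=\int_MK(x,T;y,0)\,f(y)\,d\vol_g(y).
\]
Moreover, the variance of $\bar f$ tends to zero. Thus the empirical distribution of the field converges in probability to $K(x,T;y,0)\,d\vol_g(y)$.
\end{thm}

\begin{proof}
We may assume that $f$ is smooth. Let $F$ solve $(\partial_\tau+\Delta_{g(\tau)})F=0$ with $F(0)=f$. Choose an edge of $\Gamma_n$ uniformly at random. Let $(x_j,y_j)$ be the values of $u$ at the terminals of the copy of $\Gamma_j$ containing this edge. By (M2), $(x_j,y_j)$ is a uniformly chosen step of the $k_j$-chain from $x_{j+1}$ to $y_{j+1}$. The process starts at $x_n=y_n=x$.

Call a pair \emph{good} at level $j$ if its $G_j$-distance is at most $R=\sqrt{20\log(1/t)}$. For a good pair let $O_j$ be the mean of $F(j\beta t)$ along the shortest geodesic joining it.

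Suppose that $(x_{j+1},y_{j+1})$ is good. Then $\bar k_j^{[b]}(x_{j+1},y_{j+1})\ge t^{10}$. By Theorem~\ref{thm:ricci} with $Q$ large, the $k_j$-chain and the $\bar k_j$-chain differ by $O(t^2)$ in total variation. In normal coordinates the latter is the Euclidean bridge, up to a factor $1+O(t\,\poly)$ and a negligible tail. Its steps have mean of length at most $2R/b$. Hence all of them are good, except with probability $O(t^2)$.

The derivatives of $F$ of order $i$ with respect to $G_j$ are $O(t^{i/2})$. The average of $O_j$ over the $b$ steps is the mean of $F$ along the polygon. Taylor expansion and Example~\ref{ex:flat} therefore give, discarding the bad event,
\begin{align*}
\EE\big[O_j(x_j,y_j)\,\big|\,x_{j+1},y_{j+1}\big]
&=O_j(x_{j+1},y_{j+1})-\tfrac\beta2\,\Delta_{G_j}F(j\beta t,x_{j+1})+O(t^{3/2}R^C)\\
&=O_{j+1}(x_{j+1},y_{j+1})+O(t^{3/2}R^C).
\end{align*}
Here we used $\frac\beta2\Delta_{G(j)}=\beta t\,\Delta_{g(j\beta t)}$ and the heat equation. The errors and the probabilities of bad events sum to $o(1)$ over the $n$ steps. Hence $\EE f(x_0)\to F(T,x)$, which is the formula.

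For the second moment choose two edges independently. For fixed $i$ they lie in the same copy of $\Gamma_{n-i}$ with probability $b^{-2i}$. Given $u|_{V_i}$, distinct copies are independent. With probability tending to one, the terminal values of all these copies are good pairs at $g$-distance $o(1)$ from $x$. The computation above applies to each copy. Thus
\[
\limsup_{t\to0}\big|\EE\bar f^{\,2}-F(T,x)^2\big|\le2b^{-2i}\sup|f|^2 .
\]
Now let $i\to\infty$.
\end{proof}

\begin{ex}
Let $M=S^m\subset\R^{m+1}$ be the unit sphere with $m\ge2$, and let $f(y)=\langle x,y\rangle$. Then $g(\tau)=(1-2(m-1)\tau)\,g$. For $T<1/(2m-2)$ the magnetization $\bar f$ converges in probability to
\[
\big(1-2(m-1)T\big)^{m/(2m-2)} .
\]
The limit does not depend on $b$.
\end{ex}

\subsection{The continuum limit}
In Theorem~\ref{thm:ricci} the coupling tends to zero on all scales. For positive Einstein manifolds we can keep it fixed on the largest scale while the number of scales tends to infinity. Let $V_\infty=\bigcup_nV_n$.

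\begin{thm}\label{thm:cont}
Let $(M,g)$ be a closed Einstein manifold with $\Ric(g)=\lambda g$ and $\lambda>0$. There are $j_0<0$ and nonnegative admissible kernels $k_j$, for all $j\le j_0$, such that
\[
k_{j+1}=\RG k_j\quad(j<j_0),\qquad g_{k_j}=\beta\lambda\,|j|\,g+O(\log|j|)\quad\text{as }j\to-\infty .
\]

Let $\bar k_j$ be the kernels of Proposition~\ref{prop:approx} for a fixed large $P$. For each $x\in M$ there is a probability measure $\PP^x_\infty$ on the maps $V_\infty\to M$ whose marginal on $V_i$ is $\PP^x_i[k_{j_0-i}]$. For every bounded measurable function $\Phi$ of finitely many values of the field,
\[
\lim_{n\to\infty}\int\Phi\;d\PP^x_n[\bar k_{j_0-n}]=\int\Phi\;d\PP^x_\infty .
\]
\end{thm}

\begin{proof}
We work in situation (E). By Proposition~\ref{prop:stab}(b), the kernels $\RG^{j-i}\bar k_i$ are admissible for $i\le j\le j_0$. By (c), they converge in the norm of $\BB_j$ as $i\to-\infty$. The limits $k_j$ are nonnegative and satisfy $\|k_j-\bar k_j\|\le t_j^{P-C_0-2}$. In particular they are admissible. By continuity of $\RG$ they form a trajectory. The formula for $g_{k_j}$ follows from $G_j=\beta\lambda|j|g+O(\log|j|)$.

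By (M1), the measures $\PP^x_i[k_{j_0-i}]$ are consistent, so Kolmogorov's theorem yields $\PP^x_\infty$. Again by (M1), the marginal of $\PP^x_n[\bar k_{j_0-n}]$ on $V_i$ is $\PP^x_i[\RG^{n-i}\bar k_{j_0-n}]$. Its density converges uniformly to that of $\PP^x_i[k_{j_0-i}]$.
\end{proof}

The effective coupling of this model is $t_j=1/(2\beta\lambda|j|)$ to leading order, and it tends to zero at short distances. The model is therefore asymptotically free. Only finitely many orders of perturbation theory enter its bare kernels.

\end{document}
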